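\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\E{\mathbf{E}}
\renewcommand\P{\mathbf{P}}
\newcommand\eps{\varepsilon}
\newcommand\tr{\operatorname{tr}}
\newcommand\spec{\operatorname{spec}}
\newcommand\Law{\operatorname{Law}}
\newcommand\KL{\operatorname{KL}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\newcommand\Gin{\mathcal{G}}
\newcommand\CD{\mathcal{D}}
\newcommand\CN{\mathcal{N}}
\newcommand\dd{\mathsf{d}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Universality of the whole spectrum]{Random matrices: Universality of the whole spectrum of non-Hermitian matrices}
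\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The correlations among a bounded number of eigenvalues of an $n\times n$ matrix with iid entries are known to be asymptotically the same as for a gaussian matrix. We prove universality for the joint law of all the eigenvalues. A real iid matrix with finite moments, or a complex one with independent real and imaginary parts of equal variance, can be coupled with a gaussian matrix so that all but $o(n)$ of the eigenvalues agree up to $o(1)$ times the mean spacing. Only two moments need to match and no density is assumed, so the result covers random sign matrices.

We also show that the matrix Ornstein--Uhlenbeck flow, started from a typical fixed iid matrix, brings the whole spectrum to equilibrium in this sense in time $n^{-1+\delta}$. The main tool is a loop equation that remains valid conditionally on a noisy observation of the rest of the spectrum. It comes from a vector field of very small norm that moves one eigenvalue and almost fixes the others.
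\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be an $n\times n$ matrix with iid entries of mean zero and variance one, and let $\spec(M)=\{\lambda_1,\dots,\lambda_n\}$ be its multiset of eigenvalues. By the circular law \cite{TVK}, the eigenvalues fill the disk $B(0,\sqrt n)$ with density $1/\pi$, so the mean spacing is of order one. For gaussian entries the law of $\spec(M)$ is explicit \cite{gin,edel}. The universality problem asks how much of this law survives for other entries, such as random signs.

Tao and Vu \cite{TV} proved that, for fixed $k$, the $k$-point correlation functions have the gaussian asymptotics when four moments match. The matching hypothesis was removed at the edge by Cipolloni, Erd\H os and Schr\"oder \cite{CES}, and in the bulk by Maltsev and Osman \cite{MO}, Osman \cite{Os}, and Dubova and Yang \cite{DY}. Further statistics have since been treated one at a time, among them the spectral radius \cite{CEX0}, the maximum of the characteristic polynomial \cite{CL}, and the number variance \cite{CEK,perim}.

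These results do not say that the spectrum as a whole is distributed like a gaussian spectrum. For example, draw $\lfloor e^{\sqrt n}\rfloor$ gaussian matrices once and for all, and let $M$ be a uniformly chosen one of them. This ensemble has the correct correlation functions of every fixed order. But it carries only $O(\sqrt n)$ bits, whereas the positions of $n$ eigenvalues at the scale of the spacing carry a number of bits proportional to $n$. For discrete entries it is not obvious that the spectrum is free of hidden constraints of this kind. We show that it is, to leading order.

\begin{definition}[iid matrices]
An \emph{iid matrix} is an $n\times n$ matrix whose entries are independent copies of a variable $\xi$ with $\E\xi=0$, $\E|\xi|^2=1$ and $\E|\xi|^p\le C_p$ for all $p$. Either $\xi$ is real (the \emph{real case}), or $\Re\xi$ and $\Im\xi$ are independent with variance $1/2$ (the \emph{complex case}). The law of $\xi$ may depend on $n$, but the $C_p$ may not. We write $G$ for the real or complex gaussian iid matrix, respectively.
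\end{definition}

\begin{definition}[Matching distance]
For $n$-point multisets $S,S'\subset\C$ put
$$ d(S,S'):=\min_{\pi\in S_n}\frac1n\sum_{i=1}^n\min(1,|\lambda_i-\lambda'_{\pi(i)}|).$$
For two laws of such multisets, let $\bar d$ be the infimum of $\E\, d(S,S')$ over all couplings.
\end{definition}

This is the analogue of Ornstein's distance between stationary processes. Our main result is the following.

\begin{theorem}[Universality of the whole spectrum]\label{main}
For every iid matrix $M$,
$$\bar d\big(\Law(\spec M),\Law(\spec G)\big)=o(1).$$
Equivalently, $M$ and $G$ can be coupled, and their eigenvalues labelled, so that with probability $1-o(1)$ one has $|\lambda_i(M)-\lambda_i(G)|=o(1)$ for all but $o(n)$ indices $i$.
\end{theorem}

Two consequences are immediate.

\begin{corollary}
\begin{itemize}
\item[(i)] One has $\E\Psi(\spec M)=\E\Psi(\spec G)+o(1)$, uniformly over all statistics $\Psi$, local or not, that are $1$-Lipschitz for $d$.
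\item[(ii)] With probability $1-o(1)$, the spectrum of a real gaussian matrix is at distance $d=o(1)$ from the spectrum of some matrix with entries $\pm1$.
\end{itemize}
\end{corollary}

For Hermitian matrices, couplings of whole spectra come from the fast relaxation of Dyson Brownian motion; see \cite{Bou} for gaussian divisible and smooth entries. As noted in \cite[Section 2]{TV}, this method meets a basic obstruction in the non-Hermitian case, where the eigenvalues do not evolve autonomously. Our second result says that fast relaxation holds nevertheless.

\begin{theorem}[Relaxation of the whole spectrum]\label{relax}
Fix $\delta>0$ and let $n^{-1+\delta}\le t\le1$. Let $M_0$ be an iid matrix independent of $G$, and let
\begin{equation}\label{div}
M=\sqrt{1-t}\,M_0+\sqrt t\,G .
\end{equation}
Then $\E\,\bar d\big(\Law(\spec M\mid M_0),\Law(\spec G)\big)=o(1)$.
\end{theorem}

An eigenvalue needs time about $1/n$ to move a unit distance, so one does not expect any better exponent here.

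\begin{remark}
We obtain no rate of convergence, and we do not remove the $o(n)$ exceptional eigenvalues. In particular, the theorems say nothing about eigenvalues at the edge or on the real axis.
\end{remark}

\section{Key ideas and a sketch of the proof}

Cut the disk into squares of large fixed side $L$. Local universality determines the law of the spectrum in each square. To couple all the squares at once, we show that each shares only $o(L^2)$ bits of information with a slightly noisy observation of all the others. A transportation argument in the style of Marton \cite{Mar} then gives the coupling.

The conditional law in a square is identified by a \emph{loop equation}, or Ward identity (cf.\ \cite{AHM}), which we obtain by integrating by parts along a vector field on matrices. If $Mr=\lambda r$ and $|r|=1$, then by Brauer's theorem \cite{Br} the field $rr^*$ moves $\lambda$ and no other eigenvalue. However, its norm is far too large for a gaussian component of variance $n^{-1+\delta}$. We use instead $Prr^*$, where $P$ is a soft projection onto roughly $\eta$ of the lowest left singular vectors of $M-\lambda$. This field has norm about $\sqrt{\eta/n}$, and it still moves $\lambda$ at unit speed. The price is a \emph{backflow}: the other eigenvalues move too, with a velocity vector whose $\ell^2$ norm is about one. The backflow lives at distance $\sqrt\eta$ from $\lambda$, so it can be made small by averaging over many dyadic values of $\eta$.

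This gain is only logarithmic, so we need estimates without the usual $n^{o(1)}$ losses. We prove them for $G$, and transfer them by a two moment theorem.

Finally, we must insert a gaussian component of variance much larger than $1/n$ into a possibly discrete matrix. This moves individual eigenvalues by much more than their spacing, but it hardly changes the law of the spectrum. The reason is that the $n^2$ entries push the spectrum in nearly orthogonal directions of a space of dimension $O(n)$.

\subsection{Key propositions}

Theorem \ref{main} follows from Theorem \ref{relax}, the convexity of $\bar d$, and the next result.

\begin{proposition}[Inserting a gaussian component]\label{insert}
For every iid matrix $M'$ there is a matrix $M$ of the form \eqref{div}, real or complex as $M'$ is, with $t=n^{-9/10}$ and $\bar d(\Law(\spec M),\Law(\spec M'))=o(1)$.
\end{proposition}

Fix a small $\kappa>0$. Let $D$ be the set of $z$ with $\kappa\sqrt n\le|z|\le(1-\kappa)\sqrt n$; in the real case we also require $\Im z\ge\kappa\sqrt n$. Call $z_0$ a \emph{bulk point} if $B(z_0,n^{1/10})\subset D$.

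Fix an open square $\Lambda$ centred at $0$. A \emph{test function} of a point $w$ and a configuration $S$ is a function
$$\psi(w;S)=\theta\Big(w,\sum_{w'\in S}f_1(w,w'),\dots,\sum_{w'\in S}f_k(w,w')\Big)$$
with $\theta,f_i$ fixed, smooth and compactly supported. We require that, for some fixed $C$, it vanish unless $\operatorname{dist}(w,S\cup\Lambda^c)\ge1/C$ and $S$ has at most $C$ points in a fixed disk containing $\Lambda$ and the supports of all the $f_i(w,\cdot)$. Let $\vartheta$ be a smooth compactly supported function equal to $1$ near $0$, and put
\begin{align*}
b_T(w;S)&:=\sum_{w'\in S}\frac{\vartheta(|w'|/T)}{w-w'}-\bar w,\\
\mathcal L_T\psi(S)&:=\sum_{w\in S}(\partial_w\psi+b_T\psi)(w;S\setminus\{w\}).
\end{align*}

\begin{theorem}[Conditional loop equation]\label{loop}
Let $M$ be as in Theorem \ref{relax} and let $z_0$ be a bulk point. Let $\Phi$ be a function of $M_0$ and of the eigenvalues of $M$ in $D$, smooth and symmetric in the eigenvalues. Suppose that $|\Phi|\le1$, that $\sum_j|\nabla_{\lambda_j}\Phi|^2=O(1)$, and that $\nabla_{\lambda_j}\Phi=0$ when $\lambda_j\in z_0+\Lambda$. Then for every test function $\psi$,
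$$\lim_{T\to\infty}\limsup_{n\to\infty}\big|\E\,\Phi\,\mathcal L_T\psi(\spec M-z_0)\big|=0.$$
Here $z_0$ and $\Phi$ may depend arbitrarily on $n$.
\end{theorem}

To state the two moment theorem, set
$$Y_z:=\sqrt n(M-z),\quad H_z:=\begin{pmatrix}0&Y_z\\Y_z^*&0\end{pmatrix},\quad R_z(\eta):=(H_z-\sqrt{-1}\eta)^{-1}.$$
With this normalisation the small singular values of $Y_z$ have spacing about one. Let $E_1,E_2$ be the projections onto the two blocks. A \emph{word} is a trace $\tr\prod_{i=1}^kR_{z_i}(\eta_i)E_{a_i}$ with $k\le4$.

\begin{theorem}[Two moment theorem]\label{two}
Let $\eps>0$ be fixed and sufficiently small, and let $z_0$ be a bulk point. Any iid matrix $M$ can be coupled with $G$ so that, with probability $1-O(n^{-\eps})$, all words with $|z_i-z_0|\le n^\eps$ and $n^{-\eps}\le\eta_i\le n^\eps$ agree up to $O(n^{-\eps})$.
\end{theorem}

Its consequences for correlation functions are known \cite{MO,Os,DY}, but we also need the eigenvector information.

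Section \ref{res-sec} collects resolvent estimates. We deduce Theorem \ref{relax} from Theorem \ref{loop} in Section \ref{ent-sec}, and prove Proposition \ref{insert} in Section \ref{ins-sec}. Theorem \ref{two} is proved in Section \ref{two-sec}, and Theorem \ref{loop} in Sections \ref{loop-sec} and \ref{gauss-sec}.

\section{Notation}

We write $X\ll Y$ or $X=O(Y)$ if $|X|\le CY$ with $C$ independent of $n$, and $X\asymp Y$ if $X\ll Y\ll X$. An event has \emph{overwhelming probability} if it fails with probability $O(n^{-A})$ for every $A$. Each argument has a small fixed parameter $\eps$, chosen last. We write $X\preceq Y$ if $|X|\le n^{O(\eps)}Y$ with overwhelming probability, where the implied constant does not depend on $\eps$. Regularised resolvents obey deterministic polynomial bounds, so for them we take expectations of such estimates without comment.

The operator, Frobenius and trace norms are $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$. The independent real coordinates of $M$ (its entries, or their real and imaginary parts) are $x_\alpha$, with derivatives $\partial_\alpha$. The Wirtinger derivatives in the entry $M_{ab}$ are $\partial_{ab},\bar\partial_{ab}$. A simple eigenvalue $\lambda_j$ has a unit right eigenvector $r_j$ and a left eigenvector $l_j$ with $l_j^*r_j=1$.

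The blocks of $R_z$ are $R_z^{ij}$. Thus $R^{11}=\sqrt{-1}\eta(YY^*+\eta^2)^{-1}$ and $R^{21}=(R^{12})^*=Y^*(YY^*+\eta^2)^{-1}$. We put
$$W_z:=(H_z^2+1)^{-1/4}=\begin{pmatrix}U_z&0\\0&V_z\end{pmatrix},\qquad J:=\begin{pmatrix}0&I\\0&0\end{pmatrix}.$$
Note that $U_{\lambda_j}l_j=l_j$ and $V_{\lambda_j}r_j=r_j$. In the real case $R_z^T=R_{\bar z}$ and $W_z^T=W_{\bar z}$.

\section{Resolvent estimates}\label{res-sec}

The following are known results, written in our normalisation.

\begin{proposition}[Local laws]\label{laws}
Let $M$ be an iid matrix and fix $c>0$. With overwhelming probability, $\|M\|\le3\sqrt n$ and the following hold for all $|z|,|z'|\le(1-\kappa)\sqrt n$.
\begin{itemize}
\item[(i)] $\Im R_z(\eta)_{aa}\ll1/n$ for $\eta\ge n^c$, and it equals $(1+o(1))n^{-1}\sqrt{1-|z|^2/n}$ if also $\eta\le n^{1-c}$. Consequently $|W_ze_a|^2\le n^{-1+o(1)}$.
\item[(ii)] $\|U_zV_z\|_F\le n^{-1/2+o(1)}$.
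\item[(iii)] $\|U_zU_{z'}\|_F+\|V_zV_{z'}\|_F\le n^{o(1)}(1+|z-z'|)^{-1}$.
\item[(iv)] $\sqrt n\tr R^{21}_z(\eta)=-\bar z+O(n^{o(1)}\eta^{-1/2})$ for $n^c\le\eta\le n^{1/3}$.
\end{itemize}
Moreover, for each smooth bump function $f$ adapted to a disk of radius between $1$ and $O(\sqrt n)$, with overwhelming probability
\begin{equation}\label{lcl}
\sum_jf(\lambda_j)=\frac1\pi\int_{|z|\le\sqrt n}f(z)\,dz+O(n^{o(1)}).
\end{equation}
\end{proposition}

\begin{proof}
Part (i) is the entrywise local law \cite{AEK}, and \eqref{lcl} is the local circular law \cite{BYY,AEK2}. To pass to $W_z$, use $W_z^2\ll n^c\sum_\eta\Im R_z(\eta)$, summed over dyadic $\eta\in[n^c,n]$. In the same way, (iii) follows from the bound $\tr\Im R_z(\eta)\Im R_{z'}(\eta')\le n^{o(1)}|z-z'|^{-2}$ for $\eta,\eta'\ge n^c$, due to Cipolloni, Erd\H os and Xu \cite{CEX}.

By \cite[Theorem 2.2]{CEHS}, the singular vectors belonging to the lowest $c'n$ singular values satisfy $|u_i^*v_j|\ll n^{-1/2+o(1)}+1_{i=j}\,j/n$. The other singular values are $\gg n$. Together with (i) this gives (ii). Part (iv) is the averaged local law for a regular observable \cite[Section 4]{CEHS}, applied to $J$; see also \cite{CL}.\footnote{The results of \cite{CEHS} are stated for real and complex entries, with the proofs written out in the complex case.}
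\end{proof}

The quantities in (i)--(iv) are $n^{O(1)}$-Lipschitz in $M$. We may therefore fix a smooth cutoff $0\le\chi(M)\le1$, with gradient $n^{O(1)}$, which equals $1$ with overwhelming probability and on whose support (i)--(iv) hold.

Write $O_z(u)$ for a matrix $W_zBW_z$ with $\|B\|\preceq u$. Its entries are $\preceq u/n$ and its trace norm is $\preceq u$.

\begin{lemma}[Perturbation]\label{pert}
Let $\eta\ge n^{-O(\eps)}$. A derivative of $R_z(\eta)$ of fixed order in $z,\bar z,\eta$ and of order $k$ in the entries is $O_z(n^{-k/2})$. This remains true, with the same $W_z$, after changing $O(1)$ entries by $n^{o(1)}$, or $z$ by $n^{-C\eps}$ with $C$ large.
\end{lemma}

\begin{proof}
We have $R_z=O_z(1)$, $\|\sqrt nW_ze_ae_b^*W_z\|\preceq n^{-1/2}$ and $\|\sqrt nW_zJW_z\|_F\preceq1$. Now use the Neumann series.
\end{proof}

We say that $M$ \emph{has a gaussian component} if it is as in Theorem \ref{relax}.

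\begin{lemma}[Small singular values]\label{wegner}
Let $z\in D$ and $\eta=n^{-\eps}$, and let $B\subset D$ be a unit disk. With overwhelming probability,
\begin{equation}\label{w1}
\E\big[n\,(Y_zY_z^*+\eta^2)^{-1}_{ii}\,\big|\,\text{all rows but the }i\text{th}\big]\le C\eps\log n,
\end{equation}
with $C$ independent of $\eps$. Also
\begin{equation}\label{w2}
\E\int_B\log\frac{\det(Y_zY_z^*+\eta^2)}{\det Y_zY_z^*}\,dz\ll\eta^2\log^3n .
\end{equation}
If $M$ has a gaussian component, then
\begin{equation}\label{w3}
\E\,\chi\|Y_z^{-1}\|_F\ll\log n,\qquad\E\,\chi\sum_{\lambda_j\in B}|l_j|^2\ll n .
\end{equation}
\end{lemma}

\begin{proof}
Choose, as a function of the other rows of $M-z$, a unit vector $m$ that they annihilate. Write $(M-z)m=\zeta_ie_i$. Then
$$m=\sqrt n\,\zeta_iR_z^{21}(1)e_i+V_z^4m .$$
Suppose that $\chi>0$. Comparing (i) at the scales $n^{c}$ and $2n^{c}$ gives $|R^{21}_z(1)e_i|\ge n^{-1/2-o(1)}$. Hence $|\zeta_i|\le n^{o(1)}$, and $m=V_zm'$ with $|m'|\le n^{o(1)}$. It follows that $\|m\|_\infty\le n^{-1/2+o(1)}$ and, in the real case, that $m^Tm=o(1)$ by (iii).

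Condition on other rows for which $m$ has these two properties. The characteristic function of $\zeta_i$ is then at most $e^{-c|\theta|^2}$ for $|\theta|\le n^{1/2-o(1)}$. By Esseen's inequality, $\P(|\zeta_i|\le u)\ll u^2$ for $u\ge n^{-1/3}$. A gaussian component gives the further bound $e^{-ct|\theta|^2}$ for all $\theta$, and then $\P(|\zeta_i|\le u)\ll u^2$ for all $u>0$.

By the Schur complement formula, the variable in \eqref{w1} is at most $|\zeta_i|^{-2}$. By (i) it is at most $n^{3\eps}$ with overwhelming probability. This gives \eqref{w1}.

The least singular value exceeds $n^{-\log n}$ with overwhelming probability \cite{TVs}. On this event the integrand of \eqref{w2} is $\ll\eta^2\log^2n\,\tr(Y_zY_z^*+\eta^2)^{-1}$. The complementary event is negligible, since the logarithm is locally square integrable. This gives \eqref{w2}.

The first bound in \eqref{w3} follows from $\|Y_z^{-1}\|_F^2=\frac1n\sum_i|\zeta_i|^{-2}$, on treating the terms with $|\zeta_i|<1/n$ separately. For the second, the set $\{z:|\zeta_i|\le u\}$ has area $\pi u^2(|e_i^*l_j|^2+o(1))$ near $\lambda_j$ as $u\to0$. Apply Fatou's lemma and sum over $i$.
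\end{proof}

Let $\Gin$ be the infinite Ginibre process, the determinantal process with kernel $K(z,w)=\frac1\pi e^{z\bar w-|z|^2/2-|w|^2/2}$. Its linear statistics satisfy
\begin{equation}\label{var}
\operatorname{Var}\sum_{w\in\Gin}f(w)=\frac1{2\pi^2}\iint|f(z)-f(w)|^2e^{-|z-w|^2}\,dz\,dw\ll\|\nabla f\|_2^2 .
\end{equation}
The explicit kernels \cite{gin,BS,SW} show that, for fixed $k$ and a bulk point $z_0$, the $k$-point function of $\spec G-z_0$ on $B(0,n^{1/10})$ equals that of $\Gin$ up to $O(n^{-1/3})$. In the real case one uses $\operatorname{erfc}(x)=(1+O(x^{-2}))e^{-x^2}/(x\sqrt\pi)$ in the formulae reproduced in \cite[Appendix B]{TV}.

\section{From the loop equation to relaxation}\label{ent-sec}

In this section we deduce Theorem \ref{relax} from Theorem \ref{loop}. We also use the fact that $\spec M-z_0$ converges in law to $\Gin$, with bounded moments of local counts. This follows from \eqref{lcl} and Corollary \ref{couple} below. We write $\mathbf I$ for mutual information and $\KL$ for relative entropy. Let $\Lambda$ have a large integer side $L$.

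\begin{lemma}\label{holevo}
One has $\mathbf I(\Gin\cap\Lambda;\Gin\setminus\Lambda)\ll L^{3/2}$.
\end{lemma}

\begin{proof}
By lower semicontinuity it suffices to treat the $N$-point complex Ginibre process for large $N$. Let $K_N\le K$ be its projection, and let $p_1,\dots,p_N$ be the non-zero eigenvalues of $K_N1_\Lambda K_N$. The eigenfunctions can be written $\sqrt{p_k}\,a_k+\sqrt{1-p_k}\,b_k$, with $(a_k)$ orthonormal in $L^2(\Lambda)$ and $(b_k)$ orthonormal in $L^2(\Lambda^c)$.

The density of the process is the squared modulus of the wedge product of these eigenfunctions. Expanding the product gives a Schmidt decomposition in $\bigwedge L^2(\Lambda)\otimes\bigwedge L^2(\Lambda^c)$ whose entropy is $\sum_kh(p_k)$, with $h$ the binary entropy. By Holevo's theorem \cite{Hol}, this entropy bounds the mutual information between measurements of the two factors. Finally,
$$\sum_kh(p_k)\ll\Big(\sum_kp_k(1-p_k)\Big)^{1/2}\Big(\sum_k\sqrt{p_k}\Big)^{1/2}.$$
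The first sum is the variance of the number of points in $\Lambda$, which is $O(L)$. The second is at most $\tr(K1_\Lambda K)^{1/2}$. This quantity is subadditive in $\Lambda$, translation invariant, and finite for a disk, so it is $O(L^2)$.
\end{proof}

Take the squares $z_b+\Lambda$ of a fixed tiling whose centres are bulk points. There are $O(n/L^2)$ of them. Let $\sigma$ be the reciprocal of a large integer. Displace each eigenvalue by an independent noise supported in $B(0,\sigma)$, whose density is the square of a smooth function and is positive near $0$. Divide the concentric square of side $L-2$ in $z_b+\Lambda$ into cells of side $\sigma$, and let $\omega_b$ be the $0$--$1$ vector recording which cells contain a displaced point.

The same construction applied to $\Gin$ and $\Lambda$ gives a vector $\omega$ with law $\gamma$. This law has full support, since $\Gin\cap\Lambda$ has almost everywhere positive Janossy densities.

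\begin{lemma}\label{info}
Uniformly in $b$, one has $\KL(\Law(\omega_b)\|\gamma)=o(1)$ and
$$\mathbf I\big(\omega_b;M_0,(\omega_{b'})_{b'\ne b}\big)\le CL^{3/2}+o(1),$$
where $C$ is absolute.
\end{lemma}

\begin{proof}
The first claim follows from convergence in law, as the alphabet is finite. For the second, take any sequence $b=b_n$. Let $\pi_n$ be the conditional law of $\omega_b$ given $M_0$ and the other $\omega_{b'}$; it is a random point of a fixed simplex. Along a subsequence, $(\spec M-z_b,\omega_b,\pi_n)$ converges in law to some $(\Gin,\omega,\pi)$. Here $\pi$ is the conditional law of $\omega$ given $\pi$, so the mutual information tends to $\mathbf I(\omega;\pi)$. Also, $\omega$ is obtained from $\Gin\cap\Lambda$ using noise independent of $(\Gin,\pi)$.

Let $0\le f\le1$ be continuous on the simplex, and let $\Phi$ be the average of $f(\pi_n)$ over the noise. It is not affected by eigenvalues in $z_b+\Lambda$. Its derivative in $\lambda_j$ is, up to sign, the correlation of $f(\pi_n)$ with the score of the $j$th noise variable. By Bessel's inequality, $\sum_j|\nabla_{\lambda_j}\Phi|^2=O_\sigma(1)$. Thus Theorem \ref{loop} applies.

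By \eqref{var}, $b_T$ has a limit $b_\infty$ for $\Gin$, with $\sup_{w\in\Lambda}|b_T-b_\infty|\to0$ in $L^2$. Hence
\begin{equation}\label{limloop}
\E f(\pi)\sum_{w\in\Gin}(\partial_w\psi+b_\infty\psi)(w;\Gin\setminus\{w\})=0 .
\end{equation}
By the monotone class theorem, this extends to $\psi(w;S)=g(w)\theta(S)$, where $g\in C_c^\infty(\Lambda)$ and $\theta$ is bounded, measurable, and zero when $S$ meets a given neighbourhood of the support of $g$.

Let $N=\#(\Gin\cap\Lambda)$. Disintegrate the measure $f(\pi)\,d\P$ over $(\Gin\setminus\Lambda,N)$, and let $\nu$ be the resulting law of the points $w_1,\dots,w_N$ in $\Lambda$. The outside points contribute to $b_\infty$ a holomorphic function on $\Lambda$; let $u$ be a primitive. Then $b_\infty$ at $w_i$ equals $\partial_{w_i}\log\varrho$, where
$$\varrho:=\prod_{i<j}|w_i-w_j|^2\prod_ie^{-|w_i|^2+2\Re u(w_i)}.$$
So \eqref{limloop} says that the real distribution $\nu/\varrho$ is annihilated by every $\partial_{w_i}$ on the connected set of distinct $N$-tuples in $\Lambda$. Therefore $\nu$ is proportional to $\varrho$, whatever $f$ is.

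Thus $\pi$ and $\Gin\cap\Lambda$ are conditionally independent given $(\Gin\setminus\Lambda,N)$. The entropy of $N$ is $O(\log L)$, so the claim follows from data processing and Lemma \ref{holevo}.
\end{proof}

For $f=1$ this description of the conditional laws of $\Gin$ is known; see \cite{GP,BQ}.

We can now finish the proof. Let $\mu$ be the conditional law of $(\omega_b)_b$ given $M_0$, and let $\gamma^\otimes$ be the product of copies of $\gamma$. By the chain rule and Lemma \ref{info},
$$\E\KL(\mu\|\gamma^\otimes)\ll nL^{-1/2}.$$
Pemantle and Peres \cite[Theorem 3.5]{PP} proved the following. If a determinantal process with Hermitian kernel has $m$ points on average, and $F$ changes by at most $1$ when a point is added, then
$$\P(F-\E F>a)\le3\exp\big(-a^2/(16(a+2m))\big).$$
Independent copies of $\Gin\cap\Lambda$, marked with their noise, form such a process. So if $F$ is $1$-Lipschitz for the Hamming distance and $s$ is small, then $\log\E_{\gamma^\otimes}e^{s(F-\E F)}\ll1+s^2n$. The entropy inequality gives
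$$\E_\mu F-\E_{\gamma^\otimes}F\ll s^{-1}\big(1+\KL(\mu\|\gamma^\otimes)\big)+sn .$$
Take $s=L^{-1/4}$. By Kantorovich duality, $\mu$ and $\gamma^\otimes$ can be coupled with expected Hamming distance $O(nL^{-1/4})$, on average over $M_0$. The same holds for $G$, which is the case $t=1$.

Glue these couplings and extend them to the spectra. Under $\gamma$ a cell is occupied with probability $\sigma^2/\pi-O(\sigma^4)$. The expected number of cells occupied for both matrices is therefore at least
$$|D|/\pi-O\big((L^{-1/4}+\sigma^2)n\big).$$
These cells give disjoint pairs of eigenvalues at distance at most $4\sigma$. In the real case we also pair the complex conjugates. Hence the distance in Theorem \ref{relax} is $O(\kappa+\sigma+L^{-1/4})+o(1)$. Since $\kappa,\sigma,L$ were arbitrary, Theorem \ref{relax} follows.

\section{Inserting a gaussian component}\label{ins-sec}

We now prove Proposition \ref{insert}.

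\subsection{The interpolation}

Let $\mu$ be the law of a coordinate of $M'$, with variance $v\in\{1,\frac12\}$. For a large fixed $B$, the mass $a:=\mu([-B,B])$ is at least $\frac12$, and the normalised restriction $\mu'$ of $\mu$ to $[-B,B]$ has mean $m$ and variance $v'\ge\frac14$. For $0\le s\le vt$ put
$$\mu_s:=\mu-\frac{s}{v'}(\mu'-\delta_m).$$
This is a probability measure of mean $0$ and variance $v-s$. Let $M^s$ have coordinates $x_\alpha=y_\alpha+\sqrt s\,g_\alpha$, with $y_\alpha\sim\mu_s$ and $g_\alpha$ standard gaussian, all independent. Each $M^s$ is an iid matrix, $M^0$ has the law of $M'$, and $M^{vt}$ has the form \eqref{div}.

By Taylor's formula, $\int f\,d\mu'-f(m)=\frac{v'}2\int f''\,d\nu$ for a probability measure $\nu$ on $[-B,B]$. It follows that
\begin{equation}\label{gen}
\frac d{ds}\E f(x_\alpha)=\frac12\E\,c_\alpha f''(x_\alpha)+\int_{-2B}^{2B}\E\,k_\alpha(u)f'''(x_\alpha+u)\,du .
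\end{equation}
Here $c_\alpha:=1-a^{-1}1_{|y_\alpha|\le B}$ has mean zero, and $k_\alpha(u)$ is a bounded function of $y_\alpha$ and $u$.

Fix a small $h>0$. Take a smooth partition of unity by translates $\phi_p$, $p\in h\mathbb Z^2$, supported in $B(p,2h)$, and keep those supported in $D$. With $\eta=n^{-\eps}$ put
$$F_p:=\frac1{4\pi}\int\Delta\phi_p(z)\log\det(Y_zY_z^*+\eta^2)\,dz,\qquad F:=(F_p)_p .$$
By \eqref{w2}, $F_p$ differs from $f_p:=\sum_j\phi_p(\lambda_j)$ by $o(1)$ in $L^1$.

For two spectra, the weights $\sum_p\phi_p(\lambda_i)\phi_p(\lambda'_j)/\max(f_p,f'_p)$ form a fractional matching of size $\sum_p\min(f_p,f'_p)$. So there is a matching of at least this size with all distances at most $4h$. By \eqref{lcl}, and since $h$ and $\kappa$ are arbitrary, it suffices to couple $F(M^0)$ and $F(M^{vt})$ at expected $\ell^1$ distance $o(n)$.

By duality it is enough to compare expectations of $\psi(F)$, where $|\nabla\psi|\ll n^{-1/2}$ in the Euclidean norm. Let $N$ be a standard gaussian vector. At a cost $O_h(\sigma)$ we may replace $\psi$ by $\psi_\sigma:=\E\psi(\cdot+\sigma N)$. Since $t=n^{-9/10}$, it remains to prove, for fixed $h$ and $\sigma$, that
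\begin{equation}\label{goal}
\frac d{ds}\E\psi_\sigma(F(M^s))\preceq n^{7/8}.
\end{equation}

\subsection{Near orthogonality}

Put $Q_{\alpha\beta}:=\langle\partial_\alpha F,\partial_\beta F\rangle$. By Lemma \ref{pert}, derivatives of $F_p$ of order $k\ge1$ are $\preceq n^{-k/2}$, so $Q_{\alpha\beta}\preceq1$.

\begin{lemma}\label{orth}
With sums over the off-diagonal coordinates,
$$\sum_{\alpha,\beta}Q_{\alpha\beta}^2\preceq n^3,\qquad\sum_{\alpha,\beta}|\partial_\alpha Q_{\alpha\beta}|^2\preceq n^{5/2},\qquad\sum_{\alpha,\beta}|Q_{\alpha\beta}|^3\preceq n^{11/4}.$$
With overwhelming probability, $Q_{\alpha\alpha}\le C\eps\log n$ for all off-diagonal $\alpha$, where $C$ does not depend on $\eps$.
\end{lemma}

\begin{proof}
The gradient in $M$ of $\log\det(Y_zY_z^*+\eta^2)$ is $2\sqrt nR_z^{12}$, or its real part. By Proposition \ref{laws}(iii), $\langle\nabla F_p,\nabla F_q\rangle\preceq n(1+|p-q|)^{-2}$. The sum of the squares of these numbers is the full sum of the $Q_{\alpha\beta}^2$, which gives the first bound.

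Next consider the gradient of a resolvent entry with respect to one row of $M$. It is a sum of vectors $V_zx$ and $\overline{V_z}x'$ with $|x|,|x'|\preceq1/n$. For a column, $U_z$ replaces $V_z$. Let $T_p$ be one of
$$F_p,\qquad\partial_\alpha F_p,\qquad\partial_\alpha F_p\,\partial_\beta F_p,\qquad\int_{\operatorname{supp}\phi_p}(Y_zY_z^*+\eta^2)^{-1}_{ii}\,dz,$$
and let $\tau$ be $1$, $n^{-1/2}$, $n^{-1}$, $n^{-1}$ respectively. The row gradient of $T_p$ is an average, over $z$ near $p$, of vectors of the above form with $|x|,|x'|\preceq\tau$. By (iii) again, for any row or column $\ell$ and any coefficients $\theta_p$,
\begin{equation}\label{row}
\sum_{\gamma\in\ell}\Big|\sum_p\theta_p\partial_\gamma T_p\Big|^2\preceq\tau^2\sum_{p,q}\frac{|\theta_p\theta_q|}{1+|p-q|}\ll\tau^2\sqrt n\,|\theta|^2 .
\end{equation}
Applying this to both terms of $\partial_\alpha Q_{\alpha\beta}=\langle\partial_\alpha^2F,\partial_\beta F\rangle+\langle\partial_\alpha F,\partial_\beta\partial_\alpha F\rangle$ gives the second bound. It also shows that the pairs $\alpha,\beta$ sharing an index contribute $\preceq n^{5/2}$ to $\sum Q_{\alpha\beta}^2$, and so to the third sum.

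In the two cases with $\tau=1/n$, let $T=\sum_pT_p$. By \eqref{row} its gradient in a row or column has norm $\preceq n^{-1/4}$, and its second derivatives are $\preceq1/n$. The higher moment Efron--Stein inequality \cite{BBLM} therefore gives
\begin{equation}\label{es}
T-\E[T\mid\text{the entries outside $O(1)$ given rows and columns}]\preceq n^{-1/4}.
\end{equation}

Let $\pi$ permute a bounded set of indices, and condition on the entries outside the corresponding rows and columns. Conjugation by $\pi$ preserves $F$ and the conditional law of $M^s$. So $Q_{\alpha\beta}$ and $Q_{\pi\alpha,\pi\beta}$ have the same conditional mean, and they differ by $\preceq n^{-1/4}$. If $\alpha,\beta$ involve four distinct indices, their orbit has $\gg n^4$ elements, and the first bound forces $Q_{\alpha\beta}\preceq n^{-1/4}$. This proves the third bound.

Similarly, $Q_{\alpha\alpha}$ is within $o(1)$ of its orbit average, which is
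$$\ll\frac1{n^2}\sum_p|\nabla F_p|^2\ll\frac1n\sum_i\sum_p\int_{\operatorname{supp}\phi_p}(Y_zY_z^*+\eta^2)^{-1}_{ii}\,dz .$$
For each $i$ the inner sum is $O(\eps\log n)$, by \eqref{es} and \eqref{w1}.
\end{proof}

\subsection{Proof of \eqref{goal}}

Let $\mathcal E(\Delta):=\exp(\langle\Delta,N\rangle/\sigma-|\Delta|^2/2\sigma^2)$. Then $\nabla\psi_\sigma(F+\Delta)=\E_N\nabla\psi(F+\sigma N)\mathcal E(\Delta)$ and $\E_N\mathcal E(\Delta)\mathcal E(\Delta')=e^{\langle\Delta,\Delta'\rangle/\sigma^2}$. By Cauchy--Schwarz, for any vectors $a_\alpha,b_\alpha,\Delta_\alpha$,
\begin{equation}\label{wick}
\begin{split}
&\Big|\sum_\alpha\nabla^{k+1}\psi_\sigma(F+\Delta_\alpha)[a_\alpha,b_\alpha,\dots,b_\alpha]\Big|^2\\
&\qquad\ll\frac1n\sum_{\alpha,\beta}\langle a_\alpha,a_\beta\rangle\,\partial_x^k\partial_{x'}^k\,e^{\langle\Delta_\alpha+xb_\alpha,\Delta_\beta+x'b_\beta\rangle/\sigma^2}\Big|_{x=x'=0}.
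\end{split}
\end{equation}

We apply \eqref{gen} in each coordinate. The derivatives of $\psi_\sigma(F)$ in a single coordinate are $\preceq n^{-1/2}$, so the diagonal coordinates contribute $\preceq n^{1/2}$. From now on all coordinates are off-diagonal.

\emph{The third derivatives.} Fix $|u|\le2B$. Let $\Delta_\alpha$ be the change in $F$ when $x_\alpha$ increases by $u$, and let $F'_\alpha,F''_\alpha,F'''_\alpha$ be the derivatives in $x_\alpha$ at the new point. Their norms are $\preceq1$, $n^{-1/2}$, $n^{-1}$. We must sum, with bounded weights,
$$\nabla^3\psi_\sigma[F'_\alpha,F'_\alpha,F'_\alpha]+3\nabla^2\psi_\sigma[F''_\alpha,F'_\alpha]+\nabla\psi_\sigma\cdot F'''_\alpha,$$
evaluated at $F+\Delta_\alpha$. The last terms contribute $\preceq n^{1/2}$.

For the others we use \eqref{wick}. By the last part of Lemma \ref{orth}, the exponential is $n^{O(\eps)}$. Any inner product of $F'_\alpha$ or $\Delta_\alpha$ with $F'_\beta$ or $\Delta_\beta$ is $\preceq q_{\alpha\beta}:=|Q_{\alpha\beta}|+n^{-1/2}$. The squares of the two sums are thus
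$$\preceq n^{-1}\sum q_{\alpha\beta}^3\preceq n^{7/4}\qquad\text{and}\qquad\preceq n^{-2}\sum q_{\alpha\beta}\preceq n^{3/2}.$$

\emph{The second derivatives.} By \eqref{wick}, the square of $\sum_\alpha c_\alpha\nabla^2\psi_\sigma[\partial_\alpha F,\partial_\alpha F]$ is $\ll n^{-1}\sum c_\alpha c_\beta Q_{\alpha\beta}^2$. For $\alpha\ne\beta$, the summand has mean zero once $x_\alpha$ is replaced by $0$ in $Q_{\alpha\beta}$. This replacement changes $Q_{\alpha\beta}$ by $\preceq|\partial_\alpha Q_{\alpha\beta}|+1/n$. By Lemma \ref{orth} and Cauchy--Schwarz, the mean square is $\preceq n^{-1}n^{3/2}n^{5/4}=n^{7/4}$.

The same replacement gives $\E(\sum_\alpha c_\alpha\partial_\alpha^2F_p)^2\preceq n^4n^{-5/2}$. Hence $\sum_\alpha c_\alpha\nabla\psi_\sigma\cdot\partial_\alpha^2F$ contributes $\preceq n^{3/4}$. This proves \eqref{goal}, and with it Proposition \ref{insert}.

\section{Proof of the two moment theorem}\label{two-sec}

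\subsection{Reduction to derivative bounds}

By Lemma \ref{pert} it suffices to couple the $n^{O(\eps)}$ words whose parameters lie on a grid of mesh $n^{-C\eps}$. By Strassen's theorem and mollification, it suffices to prove $\E\Phi(M)-\E\Phi(G)\preceq n^{-1/2}$ whenever $\Phi$ is a smooth function of these words with derivatives of each fixed order $\preceq1$. We regard $\Phi$ as a function on all complex matrices.

Put $\dd_{ab}:=\sqrt n\,\partial_{ab}$ and $\bar\dd_{ab}:=\sqrt n\,\bar\partial_{ab}$. Each of these has a \emph{row leg} at $a$ and a \emph{column leg} at $b$; the legs of $\bar\dd_{ab}$ are \emph{barred}. For a monomial $\CD$ of bounded order in these operators, let $\langle\CD\rangle:=\E\CD\Phi(M)$. This is $\preceq1$, and it is unchanged by relabelling the indices.

\begin{lemma}\label{vanish}
For every iid matrix and every monomial of positive order, $\langle\CD\rangle\preceq n^{-1/2}$. If some index carries an odd number of legs, then $\langle\CD\rangle\preceq n^{-1}$.
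\end{lemma}

Granting this, run the Ornstein--Uhlenbeck flow from $M$ for time $\log^2n$, after which the matrix is negligibly far from $G$. By the cumulant expansion, the time derivative of $\E\Phi$ is a sum over $\alpha$ of bounded multiples of $\E\partial_\alpha^3\Phi$ and $\E\partial_\alpha^4\Phi$, with errors $\preceq n^{-5/2}$. Off the diagonal both terms are $\preceq n^{-5/2}$ by the lemma. On the diagonal they are $\preceq n^{-3/2}$. The total is $\preceq n^{-1/2}$, and Theorem \ref{two} follows.

\subsection{Proof of Lemma \ref{vanish}}

Let $A=e_ae_b^*-e_be_a^*$; in the complex case we also allow $A=\sqrt{-1}e_be_b^*$. The vector fields $M\mapsto[A,M]$ and $M\mapsto AM$ have the form $\sum k_{\alpha\beta}x_\beta\partial_\alpha$, where $k$ is antisymmetric and has $O(n)$ non-zero coefficients. Apply such a field to $\CD\Phi$, take expectations, and use the cumulant expansion in $x_\beta$. The variance terms cancel by antisymmetry. What remains is
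\begin{equation}\label{err}
n^{-1/2}\sum_{\CD'}O(|\langle\CD'\rangle|)+O(n^{-1+O(\eps)}),
\end{equation}
a bounded sum in which each $\CD'$ has a new index carrying exactly three legs.

We obtain two identities by differentiating symmetries of $\Phi(M+\sqrt nX)$ in $X$ at $X=0$.

\emph{Conjugation.} The function $\Phi$ is invariant under conjugation by $e^{sA}$. For the real $A$, this says that the signed sum of the $\langle\cdot\rangle$ of all monomials obtained from a given one by moving one leg between $a$ and $b$ is of the form \eqref{err}. Choose a leg of $\CD$ at $a$, move it to a new index $b$, and apply this to the result. We get
\begin{equation}\label{split}
\langle\CD\rangle=\sum\pm\langle\CD''\rangle+\eqref{err},
\end{equation}
where $\CD''$ is obtained from $\CD$ by moving the chosen leg and one other leg from $a$ to $b$.

\emph{Left multiplication.} Words are unchanged when all the $Y_z$ are multiplied on the left by $e^{sA}$. This moves $M-z$ in the direction $AM-zA$. Replacing $z$ by $z_0$ here costs $\preceq n^{-1/2}$. So with $\zeta:=z_0/\sqrt n$ and $a\ne b$,
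\begin{equation}\label{left}
\big\langle\CD(\zeta\dd_{ab}+\bar\zeta\bar\dd_{ab}-\zeta\dd_{ba}-\bar\zeta\bar\dd_{ba})\big\rangle=\sum\pm\langle\tilde\CD\rangle+O(n^{-1/2+O(\eps)}),
\end{equation}
where each $\tilde\CD$ has the same order as $\CD$.

Suppose that $a$ carries an odd number of legs. Then \eqref{split} and induction on this number give $\langle\CD\rangle\preceq n^{-1/2}$. This bound applies to the $\CD'$ in \eqref{err}, so a second induction gives $\langle\CD\rangle\preceq n^{-1}$.

We prove the first claim by induction on the order $k$, calling quantities $\preceq n^{-1/2}$ negligible. Apply \eqref{split} to a row leg, unbarred say. We claim that $\langle\CD''\rangle$ is negligible unless the second leg at $b$ is a barred row leg.

The function $\CD''\Phi$ is a sum of terms in which each leg is an index of an entry of a product of resolvents. We may average over $b$, which joins the two legs at $b$. There are two cases.

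\emph{The second leg is an unbarred column leg.} Joining produces a factor $R_zJR_{z'}$, unless the two legs are the indices of one entry $R^{21}_z(\eta)_{bb}$. Such a factor gains $n^{-1/2+O(\eps)}$. For $z=z'$ this is Proposition \ref{laws}(ii). For distinct grid points it follows from
\begin{equation}\label{rjr}
\sqrt n(z'-z)R_zJR_{z'}=(1+\sqrt{-1}\eta R_z)E_2R_{z'}-R_zE_1(1+\sqrt{-1}\eta'R_{z'}).
\end{equation}
The exceptional terms arise when two factors $\dd_{pb},\dd_{bq}$ fall next to each other on one resolvent. By Proposition \ref{laws}(iv) and the bound $\partial_\eta\tr R_zJ\preceq n^{-1/2}$, we have $\tr R_z^{21}=-\bar\zeta$ up to a negligible error. So these terms amount to replacing $\dd_{pb}\dd_{bq}$ by $\bar\zeta\dd_{pq}$. This has order $k-1\ge1$, and is negligible by induction.

\emph{The second leg is an unbarred row leg or a barred column leg.} In the complex case, conjugation with $A=\sqrt{-1}e_be_b^*$ shows that $2\langle\CD''\rangle$ is of the form \eqref{err}. In the real case, joining produces $R_zE_1R_{\bar z'}$ or $R_zJR_{\bar z'}$. Since $|z-\bar z'|\gg\sqrt n$, these gain $n^{-1/2+O(\eps)}$ by Proposition \ref{laws}(iii) and \eqref{rjr}. This proves the claim.

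Call $\CD$ \emph{balanced} if every index carries equally many barred and unbarred row legs. Repeated use of the claim shows that unbalanced monomials of order $k$ are negligible; this includes the case $k=1$. The claim also reduces us to monomials with an off-diagonal factor. Such a monomial is one of the four terms on the left of \eqref{left}, and at most one of these four is balanced. The right side is negligible by induction, and $|\zeta|\ge\kappa$. This completes the proof of Lemma \ref{vanish}.

\subsection{Eigenvalues and eigenvectors}

For a simple eigenvalue $\lambda$ with unit eigenvector $r$, define
\begin{equation}\label{gdef}
P_z(\eta):=\eta^2(Y_zY_z^*+\eta^2)^{-1},\qquad g_{\lambda,\eta}(z):=r^*(M-z)^{-1}P_\lambda(\eta)r .
\end{equation}

\begin{corollary}\label{couple}
Let $\rho=n^a$, with $a>0$ fixed and sufficiently small. An iid matrix $M$ can be coupled with $G$ so that the following hold with probability $1-O(1/\rho)$.
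\begin{itemize}
\item[(i)] The eigenvalues of $G$ in $B(z_0,2\rho)$ are $\rho^{-2}$-separated. There is a matching between eigenvalues of $M$ and of $G$, covering all those in $B(z_0,\rho)$, with distances at most $\rho^{-10}$.
\item[(ii)] Suppose that $M$ has a gaussian component. On the circles of radius $\rho^{-2}/3$ about the matched eigenvalues of $G$, both matrices satisfy $\|Y_z^{-1}\|_F\le\rho^{10}$. On these circles, the functions $g_{\lambda,\eta}$ of matched eigenvalues agree up to $\rho^{-10}$, for all $1\le\eta\le\rho$.
\end{itemize}
\end{corollary}

\begin{proof}
Use Theorem \ref{two} with $n^\eps=\rho^B$, for a large constant $B$. Below, $C$ does not depend on $B$. The separation follows from the boundedness of the two-point function.

Let $f$ be supported in $B(z_0,2\rho)$. In Girko's formula
$$\sum_jf(\lambda_j)=\frac1{4\pi}\int\Delta f(z)\log\det Y_zY_z^*\,dz,$$
regularise the determinant first at $\eta=\rho^{-B}$ and then at $\eta=\rho^{B/2}$. The first change is controlled by \eqref{w2}. The second is an integral of words. After one integration by parts, the remaining term is given by Proposition \ref{laws}(iv). Thus the two linear statistics agree up to $\rho^{C-B/5}\|f\|_{C^2}$, simultaneously for all $f$. This gives a matching with distances at most $\rho^{-B/20}$, and proves (i).

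The bound on $\|Y_z^{-1}\|_F$ follows from \eqref{w3}, Markov's inequality and the mean value property. So on the circles, $Y_z^{-1}$ equals $R_z^{21}(\rho^{-B})$ up to $\rho^{C-B}$ in Frobenius norm. The matrix $X:=n^{-1/2}rl^*$ is a contour integral of $Y_z^{-1}$, and $rr^*=XX^*/\tr XX^*$. By Proposition \ref{laws}(ii), $\tr XX^*\ge n^{-o(1)}$.

Take $z'$ at distance about $\rho^{-B/40}$ from $\lambda$. By Lemma \ref{pert} and $|U_\lambda r|\le n^{-1/2+o(1)}$, up to an error $\rho^{C-B/40}$ the vector $\sqrt nP_\lambda(\eta)r$ equals
$$\sqrt nP_{z'}(\eta)r=\frac{\eta^2R_{z'}^{12}(\eta)r}{\lambda-z'}.$$
Substitute these expressions in $g_{\lambda,\eta}(z)=\tr(Y_z^{-1}\sqrt nP_\lambda(\eta)rr^*)$. This expresses it through contour integrals of words, and the same contours and the same $z'$ serve for both matrices. The total discrepancy is at most $\rho^{C-B/40}$.
\end{proof}

\section{Proof of the loop equation}\label{loop-sec}

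\subsection{The vector field}

Let $\CN:=\{2^in^\eps:1\le i\le\log\log n\}$. Let $\lambda$ be a simple eigenvalue with eigenvectors $l,r$, and put $Z:=M-\lambda$. For $\eta\in\CN$ let
$$\Gamma_\eta:=Z^*(ZZ^*+\eta^2/n)^{-1}=\sqrt nR^{21}_\lambda(\eta),$$
so that $P_\lambda(\eta)=1-Z\Gamma_\eta$. Let $\Gamma$ and $P$ be the averages of $\Gamma_\eta$ and $P_\lambda(\eta)$ over $\CN$. Our vector field is $yr^*$, where $y:=Pr$.

Since $l^*P=l^*$, this field moves $\lambda$ with velocity $1$. It moves any other eigenvalue $\lambda_j$ with velocity
$$\beta_j:=(l_j^*y)(r^*r_j).$$
Let $|\beta|$ be the $\ell^2$ norm over the $\lambda_j\in D\setminus\{\lambda\}$. Let $Z^+$ be the Moore--Penrose inverse of $Z$. Then $Z^\#:=(1-rl^*)Z^+(1-rl^*)$ is the constant term of $(M-z)^{-1}$ at $z=\lambda$.

\begin{lemma}[Divergence]\label{diver}
One has
$$\sum_{a,b}\partial_{ab}(yr^*)_{ab}=\sum_{\lambda_j\ne\lambda}\frac1{\lambda-\lambda_j}+\tr\Gamma+l^*\Gamma r .$$
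\end{lemma}

\begin{proof}
By linearity we may take a single $\eta$. Perturbation theory gives
\begin{equation}\label{derivs}
\partial_{ab}Z=e_ae_b^*-\bar l_ar_b,\quad\partial_{ab}P=-P(\partial_{ab}Z)\Gamma,\quad\partial_{ab}(rr^*)=-Z^+(\partial_{ab}Z)rr^*,
\end{equation}
where $l_a,r_b$ are coordinates of $l,r$. The sum is therefore
$$-(\tr P)\,r^*\Gamma r+l^*\Gamma r-\tr PZ^++l^*Z^+r .$$
Now $r^*\Gamma=0$ and $Z^+Z=1-rr^*$, so $\tr(1-P)Z^+=\tr\Gamma$. Also $\tr Z^+-l^*Z^+r=\tr Z^\#=\sum_{\lambda_j\ne\lambda}(\lambda_j-\lambda)^{-1}$.
\end{proof}

On the support of $\chi$, Proposition \ref{laws}(ii) gives $y=U_\lambda y'$ with $|y'|\le n^{-1/2+O(\eps)}$. Also $\Gamma=\sqrt nV_\lambda BU_\lambda$ with $\|B\|\le1$. Hence
\begin{equation}\label{crude}
r^*Pr\le\frac{n^{O(\eps)}}n,\qquad|\beta_j|\le\frac{n^{O(\eps)}|l_j|}{\sqrt n\,(1+|\lambda_j-\lambda|)^2},\qquad|l^*\Gamma r|\le\frac{n^{o(1)}|l|}{\sqrt n}.
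\end{equation}

\begin{proposition}[Backflow]\label{back}
Let $M$ have a gaussian component, and let $\eps$ be small enough. Put $\Xi:=\max_{\lambda\in z_0+\Lambda}(|\beta|+|l^*\Gamma r|)$. Then $\E\chi\Xi=o(1)$.
\end{proposition}

\begin{proof}
The case $M=G$ is proved in Section \ref{gauss-sec}, for every fixed $\Lambda$. We deduce the general case. By \eqref{crude} and \eqref{w3},
\begin{equation}\label{l2}
\E\chi\Xi^2\le n^{C_0\eps}
\end{equation}
for a constant $C_0$. Let $\rho:=n^{2C_0\eps}$. By the same bounds, the $\beta_j$ with $|\lambda_j-z_0|\ge\rho$ contribute $o(1)$.

Now apply Corollary \ref{couple}. By \eqref{l2}, its exceptional event contributes $o(1)$. The average over $\CN$ of $g_{\lambda,\eta}(z)$ is $r^*(M-z)^{-1}y$. This function has residue $-\beta_j$ at $\lambda_j$, and constant term $r^*Z^\#y=l^*\Gamma r$ at $\lambda$. So each of these $O(\rho^6)$ numbers agrees with its gaussian counterpart up to $O(\rho^{-10})$. The claim follows from the gaussian case for a slightly larger square.
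\end{proof}

\subsection{Integration by parts}

Write $\psi_\lambda:=\psi(\lambda-z_0;(\spec M\setminus\{\lambda\})-z_0)$, and consider the matrix-valued function
$$\mathcal V:=\chi\Phi\sum_\lambda\psi_\lambda\,yr^* .$$
The sum has $O(1)$ non-zero terms, each at an isolated eigenvalue. For these, Cauchy's formula bounds $|l|+\|Z^\#\|$ by a constant times the integral of $\|(M-z)^{-1}\|$ over a disk of fixed radius about $z_0$. So by \eqref{w3},
\begin{equation}\label{iso}
\E\chi\sum_\lambda|\psi_\lambda|(|l|+\|Z^\#\|)\ll\sqrt n\log n .
\end{equation}

The function $\mathcal V$ is continuous in $M$. It is smooth off the set where two eigenvalues in $D$ collide, which has real codimension two. Its gradient is integrable by \eqref{w3} and \eqref{iso}. We may therefore integrate by parts in $G$, conditionally on $M_0$. In the complex case this gives
\begin{equation}\label{ibp}
\E\sum_{a,b}\partial_{ab}\mathcal V_{ab}=t^{-1/2}\,\E\tr G^*\mathcal V .
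\end{equation}
In the real case $\partial_{ab}$ is replaced by $\partial_{ab}+\bar\partial_{ab}$. The terms in which $\chi$ is differentiated are negligible. We examine the others in turn.

\emph{The right-hand side.} Put $X:=t^{-1/2}G-M$. Then $t^{-1/2}y^*Gr=\lambda r^*Pr+r^*PXr$, and the first term is $\preceq n^{-1/2}$ by \eqref{crude}. For the second it suffices to bound $\sup_{z\in z_0+\Lambda}\|N_z\|_F$, where
$$N_z:=V_z^4P_z(\eta)XV_z^4,\qquad\eta\in\CN .$$
By the Sobolev inequality, it is enough to bound $\E\|N_z\|_F^2$, and the same for the $z$-derivatives of order at most two, at each fixed $z$.

Each such square has the form $\sum X_{ab}\overline{X_{cd}}\,f_{abcd}(M)$. By Lemma \ref{pert} and Proposition \ref{laws}(ii), the $k$th derivatives of $f_{abcd}$ in the entries are $\preceq n^{-3-k/2}$. The variable $X_{ab}$ is orthogonal to $1$, $M_{ab}$ and $\overline{M_{ab}}$, and it has bounded correlation with each higher monomial in $M_{ab},\overline{M_{ab}}$. By Taylor expansion to high order in two entries, each term with $(a,b)\ne(c,d)$ has expectation $\preceq n^{-5}$. The remaining $n^2$ terms are each $\preceq n^{-3}/t$. So the right side of \eqref{ibp} is $\preceq(nt)^{-1/2}$, which is $o(1)$ if $\eps$ is small compared with $\delta$.

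\emph{The conjugate derivatives in the real case.} The adjoints of \eqref{derivs} give
$$\sum_{a,b}\bar\partial_{ab}(yr^*)_{ab}=-y^T(\Gamma+Z^+)^*\bar r+(l^T\Gamma^*y)(r^*\bar r)+(l^Ty)(Z^+r)^*\bar r .$$
By Proposition \ref{laws}(iii) at $\lambda$ and $\bar\lambda$, we have $|y^TU_\lambda|\preceq1/n$, $|l^TU_\lambda|\preceq|l|/\sqrt n$ and $r^*\bar r\preceq1/\sqrt n$. Also $\|Z^+U_\lambda^{-1}\|\le\sqrt n+\|Z^+\|$. Finally, $Z^+=(1-rr^*)Z^\#(1-ll^*/|l|^2)$, so $\|Z^+\|\le\|Z^\#\|$ and $|Z^+r|\le\|Z^\#\|/|l|$. The displayed sum is thus $\preceq(\sqrt n+|l|+\|Z^\#\|)/n$, which is negligible by \eqref{iso}.

When $\bar\partial_{ab}$ falls on $\Phi\psi_\lambda$, the derivative in $\bar\lambda_j$ has coefficient $(l_j^Ty)(r^*\bar r_j)\preceq n^{-3/2}|l_j|$. By \eqref{w3}, these coefficients have expected $\ell^2$ norm $\preceq n^{-1/2}$.

\emph{The main terms.} The holomorphic derivative of $\Phi\psi_\lambda$ along $yr^*$ is $\Phi\,\partial_\lambda\psi_\lambda+O(|\beta|)$, by the hypotheses on $\Phi$. By Proposition \ref{laws}(iv), $\tr\Gamma=-\bar\lambda+o(1)$. Lemma \ref{diver} and Proposition \ref{back} now turn \eqref{ibp} into
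\begin{equation}\label{almost}
\E\,\Phi\sum_\lambda\Big(\partial_\lambda\psi_\lambda+\psi_\lambda\Big(\sum_{\lambda_j\ne\lambda}\frac1{\lambda-\lambda_j}-\bar\lambda\Big)\Big)=o(1).
\end{equation}

\emph{The far field.} By Newton's theorem, the inner bracket in \eqref{almost} differs from $b_T$ by the linear statistic of
$$z\mapsto\frac{1-\vartheta(|z-z_0|/T)}{\lambda-z},$$
centred as in \eqref{lcl}. Split this function smoothly into dyadic annuli of radii $T'\gg T$. By \eqref{lcl}, each piece is $O(n^{o(1)}/T')$. For $T'\le n^c$ with $c$ small, Corollary \ref{couple}(i) and \eqref{var} improve this to $O(1/T')+O(n^{-c})$ in $L^1$. The pieces are holomorphic in $\lambda$, so these bounds hold for the supremum over $z_0+\Lambda$. The total is $O(1/T)+o(1)$, and Theorem \ref{loop} follows.

\section{The backflow for gaussian matrices}\label{gauss-sec}

It remains to prove Proposition \ref{back} for $M=G$. By \eqref{l2} we may discard events of probability $O(n^{-A})$. We use partial Schur decompositions, as in \cite{edel,BD}. We write out the real case; in the complex case one deletes the row, column and coordinate belonging to the conjugate eigenvalue.

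\subsection{Schur decomposition}

In an orthonormal basis that begins with $r$, whose first two vectors span $r$ and $\bar r$, and whose other vectors are real,
$$Z=\begin{pmatrix}0&\gamma&C_1\\0&\nu&C_2\\0&0&Z'\end{pmatrix},\qquad\nu=\bar\lambda-\lambda,\quad Z'=G'-\lambda .$$
Here $|\nu|\gg\sqrt n$. Since $|\gamma|/(|\gamma|^2+|\nu|^2)^{1/2}=|r^*\bar r|\preceq n^{-1/2}$, we have $\gamma\preceq1$.

The Jacobian of this decomposition \cite{edel} shows the following. In the expectation of a sum over $\lambda$, and conditionally on the top left block, the matrices $C=\binom{C_1}{C_2}$ and $G'$ are independent. The first is a standard gaussian matrix, multiplied on the left by a $2\times2$ unitary. The second has the gaussian law weighted by $|\det(G'-\lambda)|^2$.

This weight preserves overwhelming probability. To see this, let $G'$ be gaussian of size $N$. Then $\E|\det(G'-\lambda)|^2=N!\sum_{j\le N}|\lambda|^{2j}/j!\asymp N!e^{|\lambda|^2}$. By the duality formulae for characteristic polynomials (see \cite{SS}), $\E|\det(G'-\lambda)|^4$ equals
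$$\E\det(|\lambda|^2+QQ^*)^N\qquad\text{or}\qquad\E\operatorname{Pf}\begin{pmatrix}Q&\Sigma\\-\Sigma&Q^*\end{pmatrix}^N$$
in the complex and real cases. Here $\Sigma=\operatorname{diag}(\lambda,\lambda,\bar\lambda,\bar\lambda)$, and $Q$ is a standard complex gaussian matrix, $2\times2$ or $4\times4$ antisymmetric respectively. By the arithmetic-geometric mean inequality, both are at most $\E(|\lambda|^2+x/2)^{2N}$, where $x$ is a gamma variable of shape $6$. This is at most $n^{O(1)}(N!e^{|\lambda|^2})^2$, and Cauchy--Schwarz gives the assertion.

In particular, Proposition \ref{laws} holds for $G'$. Put
$$A_\eta:=(Z'^*Z'+\eta^2/n)^{-1},\qquad\hat A_\eta:=A_\eta/\tr A_\eta .$$
Then $\tr A_\eta\asymp n/\eta$ and $\|\hat A_\eta\|_F\ll\eta^{-1/2}$.

Write $-\Gamma_\eta r=(0,w_2,w_\eta)$ and $P_\lambda(\eta)r=(y_1,y_2,Z'w_\eta)$. The relations $P_\lambda(\eta)=1-Z\Gamma_\eta$ and $Z^*P_\lambda(\eta)=\frac{\eta^2}n\Gamma_\eta$ read
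\begin{align*}
y_1&=1+\gamma w_2+C_1w_\eta,&y_2&=\nu w_2+C_2w_\eta,\\
\tfrac{\eta^2}nw_2&=-\bar\gamma y_1-\bar\nu y_2,&w_\eta&=-A_\eta(C_1^*y_1+C_2^*y_2).
\end{align*}
We know that $y_1\preceq1/n$ and $w_2\preceq1$. The third relation gives $y_2\preceq n^{-3/2}$, and then the second and fourth give $w_2\preceq n^{-1/2}$. By gaussian concentration, $C\hat A_\eta C^*=I+O(\eta^{-1/3})$ with overwhelming probability. Solving the first relation for $y_1$, we obtain
\begin{equation}\label{weta}
w_\eta=-\hat A_\eta C^*\big(e_1+O(\eta^{-1/3})\big).
\end{equation}

\subsection{Orthogonality of the scales}

\begin{lemma}\label{scales}
With overwhelming probability the following holds. If $e$ is a unit left eigenvector of $G'$ with eigenvalue $\lambda_j\in D$, if $s=|\lambda_j-\lambda|$, and if $\eta\le\eta'$ lie in $\CN$, then
$$e^*\hat A_\eta\hat A_{\eta'}e\ll\frac1n\cdot\frac\eta{(s^2+\eta)(s^2+\eta')}.$$
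\end{lemma}

\begin{proof}
We may take $\lambda$ fixed and $G'$ gaussian. Perform a second Schur decomposition, this time with $e$ as the last basis vector:
$$Z'=\begin{pmatrix}Z''&c_2&c_1\\0&\bar\lambda_j-\lambda&\gamma'\\0&0&\lambda_j-\lambda\end{pmatrix}.$$
As before, $\gamma'\preceq1$, and $c_1,c_2$ are gaussian and independent of $Z''$. For $u>0$ define $\Theta(u)$ by
$$s^2+\Theta(u):=\frac1{e^*(Z'^*Z'+u)^{-1}e}=\min_{e^*v=1}\big(|Z'v|^2+u|v|^2\big).$$
The function $\Theta$ is non-negative and concave. Minimising over the first block of $v$ gives
$$\Theta(u)=\min_{x\in\C}\Big((c_1+xc_2)^*\Pi(c_1+xc_2)+|(\bar\lambda_j-\lambda)x+\gamma'|^2+u(1+|x|^2)\Big),$$
where $\Pi:=u(Z''Z''^*+u)^{-1}$.

For $u=\eta^2/n$ we have $c_i^*\Pi c_i\asymp\tr\Pi\asymp\eta$ with overwhelming probability. Choosing $x$ to cancel the middle term gives $\Theta\ll\eta$. Since $|\bar\lambda_j-\lambda|\gg\sqrt n$, the minimiser must then be $o(1)$. Hence $\Theta(\eta^2/n)\asymp\eta$.

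With $u'=\eta'^2/n$, the resolvent identity gives
$$e^*A_\eta A_{\eta'}e=\frac{\Theta(u')-\Theta(u)}{u'-u}\cdot\frac1{(s^2+\Theta(u))(s^2+\Theta(u'))},$$
with a derivative in place of the quotient if $u=u'$. By concavity, the quotient is at most $\Theta(u')/u'\ll n/\eta'$. Dividing by $\tr A_\eta\tr A_{\eta'}\asymp n^2/\eta\eta'$ gives the claim.
\end{proof}

Let $l'_j,r'_j$ be the normalised eigenvectors of $G'$ for $\lambda_j\in D$. Then $(0,0,l'_j)$ and $(x_1,x_2,r'_j)$ are dual eigenvectors of $G$, where
$$(\lambda_j-\bar\lambda)x_2=C_2r'_j,\qquad(\lambda_j-\lambda)x_1=\gamma x_2+C_1r'_j .$$
In particular $|l'_j|\le|l_j|$. Since $y=r-Z\Gamma r$, we get
$$|\beta_j|\le2\,|Cr'_j|\,\Big|\frac1{|\CN|}\sum_{\eta\in\CN}l_j'^*w_\eta\Big| .$$
Insert \eqref{weta} and integrate over $C$. By Cauchy--Schwarz and Lemma \ref{scales}, the conditional expectation of $|\beta|^2$, off the discarded events, is
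$$\ll\frac1n\sum_{\lambda_j\in D}\theta(|\lambda_j-z_0|)\,|l'_j|^2,\qquad\theta(s):=\frac1{|\CN|^2}\sum_{\eta\le\eta'}\frac\eta{(s^2+\eta)(s^2+\eta')}.$$
The error term in \eqref{weta} is absorbed here, because $|\CN|\eta^{-2/3}=o(1)$.

We may assume that $\chi=1$ with conditional probability at least $1/2$, so the factor $\chi$ can be reinstated. Take square roots, replace $|l'_j|$ by $|l_j|$, and sum over $\lambda\in z_0+\Lambda$. The number of such $\lambda$ has bounded second moment. By Cauchy--Schwarz and \eqref{w3},
$$\Big(\E\chi\max_\lambda|\beta|\Big)^2\ll\int_\C\theta(|z|)\,dz+o(1)\ll\frac1{|\CN|^2}\sum_{\eta\le\eta'}\frac\eta{\eta'}\Big(1+\log\frac{\eta'}\eta\Big)+o(1).$$
The right-hand side is $O(1/|\CN|)+o(1)=o(1)$.

\subsection{The term $l^*\Gamma r$}

By \eqref{crude} and \eqref{w3}, $\E\chi\max_\lambda|l^*\Gamma r|^2\le n^{o(1)}$. So we may now discard events of probability $n^{-c}$. The matrix $Z'^{-1}$ is a corner of $Z^\#$. By Corollary \ref{couple}(ii) with $\rho=n^{\eps/100}$, we may therefore assume that $\|Z'^{-1}\|\le n^{1/2+\eps/10}$.

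We have $l^*=\big(1,-\frac\gamma\nu,-(C_1-\frac\gamma\nu C_2)Z'^{-1}\big)$. By \eqref{weta},
$$|l^*\Gamma_\eta r|\ll n^{-1/2}+\|CZ'^{-1}\hat A_\eta C^*\| .$$
The expectation over $C$ of the last norm is $\ll\|Z'^{-1}\hat A_\eta\|_1$. Let $U',V'$ be the analogues of $U_\lambda,V_\lambda$ for $G'$. Then
$$Z'^{-1}=\sqrt n\,V'B_1U',\quad\|B_1\|\ll n^{\eps/10},\qquad\hat A_\eta=V'B_2,\quad\|B_2\|\ll\eta^{-1/2}.$$
By Proposition \ref{laws}(i) and (ii),
$$\|Z'^{-1}\hat A_\eta\|_1\ll n^{1/2+\eps/10}\eta^{-1/2}\|V'\|_F\|U'V'\|_F\le n^{-\eps/3}.$$
This completes the proof of Proposition \ref{back}, and hence of Theorems \ref{loop}, \ref{relax} and \ref{main}.

\end{document}
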